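# Rationality of complete intersections, one prime at a time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a very general complex hypersurface of degree $d\ge5$ and any positive dimension. We show that $X$ is not $p$-retract rational for any prime $p<d$. In large dimension $X$ is $p$-retract rational for every other prime, so the bound is exact. The same holds for complete intersections of largest degree $d\ge 3$, apart from four multidegrees which we leave open. We degenerate $X$ to a fibration over an elliptic curve, and take apart the diagonal of its generic fibre along a flag of fixed divisors of a cyclic group.

## 1 Introduction

### 1.1 Rationality at a prime

A smooth hypersurface is unirational once its dimension is large compared with its degree. The classical parametrisations have large degree, and we ask which prime factors of that degree are unavoidable. We use a notion introduced by Merkurjev [Me].

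**Definition 1.** Let $p$ be a prime. A variety $X$ over a field $K$ of characteristic zero is *$p$-retract rational* if there are an open set $U\subset\mathbb P^N_K$ and a morphism $U\to X$ whose generic fibre has a closed point of degree prime to $p$.

This property survives field extension. Stably rational and retract rational varieties have it for all $p$.

### 1.2 The main theorem

A complex complete intersection is *very general* if the coefficients of its equations are algebraically independent over $\mathbb Q$.

**Theorem 2.** *Let $\mathbf d=(d_1,\dots,d_c)$ with $2\le d_1\le\dots\le d_c=d$. Assume that $d\ge3$ and that $\mathbf d$ is not $(3)$, $(4)$, $(2,3)$ or $(2,4)$. Let $X\subset\mathbb P^{n+c}$ be a very general complete intersection of multidegree $\mathbf d$ and dimension $n\ge1$.*

1. *If $p<d$, then $X$ is not $p$-retract rational.*
2. *If $p\ge d$ and $n$ exceeds a bound depending only on $\mathbf d$, then $X$ is $p$-retract rational.*

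**Corollary 3.** *Let $X$ be a very general hypersurface of degree $d\ge5$ and dimension $n\geq 1$. The degree of any dominant rational map $\mathbb P^{n+r}\dashrightarrow X\times\mathbb P^r$ is divisible by every prime less than $d$.*

Part 1 is the new statement. Part 2 comes from keeping track of degrees in a classical construction.

### 1.3 Known results

If a smooth projective variety is $p$-retract rational, then its *torsion order*, the least multiple of the diagonal that decomposes, is prime to $p$. Earlier obstructions go through this number and the specialisation method of Voisin and Colliot-Thélène–Pirutka.

Schreieder [S] proved that the torsion order of a very general Fano hypersurface of degree $d\ge4$ and dimension $n\ge3$ is divisible by every $m\le d-\log_2n$. Lange and Schreieder [LS] enlarged this range, and Lange and Zhang [LZ] treated complete intersections. For a fixed multidegree these bounds cover finitely many dimensions.

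At the prime $2$, the restriction on the dimension was removed by Hotchkiss [H] for $d\ge5$, and by Böhning, von Bothmer, Pirutka and Zhang [BBPZ] for quartics. Liang and Xu [LX] extended their results to complete intersections. Theorem 2 treats every prime, independently of the dimension and with the optimal bound on $d$.

### 1.4 The method

Consider the affine hypersurface
$$x_1^2+x_2^3+1+y_1^p+y_1y_2^p+\dots+y_{k-1}y_k^p=0 .$$
Its degree does not grow with $k$, and it carries a faithful action of $\mu_{p^k}$. The subgroup $\mu_p$ fixes a divisor, which is the same hypersurface with $k-1$ in place of $k$. After $k$ steps we reach an elliptic curve. We show that a relation for the equivariant diagonal would descend all the way to this curve, where it cannot hold. We then twist the hypersurface over a second elliptic curve, and realise the result as a limit of complete intersections.

Several ingredients are borrowed. Degenerations of the form $Q=tx$ go back to Mori [Mo], and [BBPZ] degenerate in the normal directions of a nonlinear subvariety. Fixed curves of positive genus obstruct stable linearisability of surfaces in [BP]. Equivariant specialisation appears in [KT]. The descent to a fixed divisor is in the spirit of Smith theory.

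### 1.5 What is left open

We do not prove that every $p<d$ divides the torsion order. Lemma 6(c) uses chains of rational curves, and we have no analogue of it for rational equivalence.

Part 2 holds for all multidegrees, but our proof of part 1 does not reach the four excluded ones. In particular it says nothing about cubic hypersurfaces. For quartics of large dimension, [BBPZ] and part 2 leave exactly one prime undecided.

**Question 4.** Is a very general quartic of large dimension $3$-retract rational?

### 1.6 Conventions

Fields have characteristic zero and varieties are geometrically integral. We fix a prime $p$. We write $\operatorname{Ch}$ for Chow groups modulo $p$, and $\operatorname{Ch}_G$ for their equivariant version [EG]. Groups act diagonally on products.

Table 1 collects the degenerations used for part 1. The Appendix proves part 2.

## 2 Moving the generic point

Let $X$ be a proper $K$-variety of positive dimension. A point of $X(L)$ is *generic* if its image is the generic point of $X$, and *special* otherwise. If $L\supset K(X)$, there is a tautological generic point $\eta\in X(L)$. Two points of $X(L)$ are *$R$-equivalent* if they are joined by a chain of maps $\mathbb P^1_L\to X$, each sending $0$ and $\infty$ to consecutive points of the chain.

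**Definition 5.** The variety $X$ satisfies *condition $(R_p)$* if there is a finite extension $L/K(X)$ of degree prime to $p$ such that $\eta$ is $R$-equivalent to a special point of $X(L)$.

We always stop the chain at its first special point. Every curve of the chain then dominates $X$, and so lifts uniquely to any other proper model. Thus $(R_p)$ is a birational condition, and it makes sense for varieties that are not proper.

**Lemma 6.**

(a) *A $p$-retract rational variety of positive dimension satisfies $(R_p)$.*

(b) *Let $\mathcal X$ be integral, proper and flat over a discrete valuation ring. Let the variety $Z$ be a component of the special fibre, and assume that $\mathcal X$ is smooth over the base at the generic point of $Z$. If the generic fibre satisfies $(R_p)$, then so does $Z$.*

(c) *Let $Z\to E$ be a morphism from a complex variety to a curve of genus one. Assume that its generic fibre $Z_K$ is a variety of positive dimension over $K=\mathbb C(E)$. If $Z$ satisfies $(R_p)$ over $\mathbb C$, then $Z_K$ satisfies it over $K$.*

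(d) *If a $K$-variety satisfies $(R_p)$, then it has a smooth dense open set $V$ with $[\Delta_V]=0$ in $\operatorname{Ch}(V\times_KV)$.*

*Proof.* (a) Over some $L$ of degree prime to $p$, the point $\eta$ lifts to $U\subset\mathbb P^N$. Join the lift by a line to a $K$-point of $U$, and map this line to a proper model of $X$.

(b) Let $\xi$ be the generic point of $Z$. Then $\mathcal O_{\mathcal X,\xi}$ is a discrete valuation ring. The formula $\sum e_if_i=[L:K(X)]$ shows that it has an extension $O\subset L$ whose residue field $L_0$ has degree prime to $p$ over the function field of $Z$.

Reduction $\mathcal X(L)=\mathcal X(O)\to\mathcal X(L_0)$ preserves $R$-equivalence [K]. Indeed, a rational map $\mathbb P^1_O\dashrightarrow\mathcal X$ is resolved by blowing up closed points. In the resulting tree of curves, the path from the section $0$ to the section $\infty$ consists of copies of $\mathbb P^1_{L_0}$ meeting at rational points.

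The point $\eta$ reduces to the tautological point of $Z$. A special point reduces to a point whose image is not $\xi$, because $\xi$ has codimension one and lies in the special fibre. Stop the reduced chain at its first point whose image is not $\xi$. Each curve up to that point passes through $\xi$, and hence lies in $Z$.

(c) Take $Z$ proper and $E$ smooth and projective. Every map $\mathbb P^1_L\to E_L$ is constant. So the whole chain lies over the image of $\eta$ in $E(L)$, and it is a chain in the $K$-variety $Z_K$.

(d) Choose a smooth $V$ that misses the special point, and put $F=K(X)$. Then $[\eta]=0$ in $\operatorname{CH}_0(V_L)$. Push forward to $V_F$. Since $[L:F]$ is prime to $p$, the tautological point vanishes in $\operatorname{Ch}_0(V_F)$. Spread this relation out and shrink $V$. ∎

## 3 Equivariant diagonals

### 3.1 Negligible actions

**Definition 7.** A faithful action of a finite cyclic group $G$ on a complex variety $X$ is *negligible* if there is a smooth dense $G$-stable open set $V\subset X$ with $[\Delta_V]=0$ in $\operatorname{Ch}_G(V\times V)$.

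This is an equivariant birational invariant. On a small enough $V$ the action is free, and every character of $G$ is the weight of a nowhere vanishing semi-invariant function.

**Example 8.** A curve of genus one with the trivial group is not negligible. Otherwise, on the square of its smooth completion, the diagonal would be linearly equivalent to $p$ times a divisor plus fibres of the two projections. The identity of the Jacobian would then be divisible by $p$.

### 3.2 Passing to a fixed divisor

**Proposition 9.** *Let a nontrivial cyclic $p$-group $G$ act diagonally on $\mathbb A^m\times\mathbb A^1$, with coordinates $(z,y)$ and $m\ge2$. Assume that $G$ acts faithfully on $y$, and that its subgroup $H$ of order $p$ acts trivially on $z$.*

*Let $f(z)$ be irreducible, let $g(z)$ be prime to $f$, and assume that $f$ and $gy^p$ are invariant. Put*
$$X=\{f+gy^p=0\},\qquad Y=\{f=0\}\subset\mathbb A^m,$$
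*and assume that $\bar G=G/H$ acts faithfully on $Y$. If the action of $G$ on $X$ is negligible, then so is the action of $\bar G$ on $Y$.*

*Proof.* Let $P\subset\mathbb A^m$ be a stable open set meeting $Y$, on which $g\neq0$, and such that $Y\cap P$ is smooth with free $\bar G$-action. Replace $X$ and $Y$ by their parts over $P$. Then $X$ is smooth and $X/H=P$. The fixed locus of $H$ is the divisor $\{y=0\}$, which we identify with $Y$.

*Step 1: moving the diagonal into $Y\times Y$.* By hypothesis and the localisation sequence, $[\Delta_X]$ is a sum of equivariant classes supported on
$$Y\times X,\qquad X\times Y,\qquad D\times X,\qquad X\times D.$$
Here $D\subset X$ is a stable closed set that does not contain $Y$.

Let $\gamma$ be the class on $Y\times X$. It has dimension $m$. Since $H$ acts trivially on $Y$ and freely on $X\setminus Y$, we have
$$\bigl(Y\times(X\setminus Y)\bigr)/G=\bigl(Y\times(P\setminus Y)\bigr)/\bar G .$$
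The right side is open in $(Y\times\mathbb A^m)/\bar G$, which is a vector bundle of rank $m$ over $Y/\bar G$. Every $m$-dimensional class on it is therefore pulled back from a zero-cycle on $Y/\bar G$.

After we remove finitely many orbits from the first factor, $\gamma$ thus comes from $Y\times Y$. This leaves a dense subset of $Y$, because $\dim Y\ge1$. Treat the class on $X\times Y$ in the same way.

Now remove these orbits and $D$ from $X$, keeping the names $X$ and $Y$. Writing $i\colon Y\times Y\to X\times X$ for the inclusion, we get
$$[\Delta_X]=i_*\beta,\qquad \beta\in\operatorname{Ch}_G(Y\times Y).$$

*Step 2: restricting to $Y\times Y$.* The normal bundle of $Y$ in $X$ is the trivial bundle twisted by a faithful character $\chi$. Put $u=c_1(\chi)$. The excess intersection and self-intersection formulas give $i^*[\Delta_X]=u[\Delta_Y]$ and $i^*i_*\beta=u^2\beta$. Hence
$$u\,[\Delta_Y]=u^2\beta. \tag{1}$$

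*Step 3: cancelling $u$.* Shrink $Y$ until it has a nowhere vanishing semi-invariant of weight $\chi^p$, and put $S=(Y\times Y)/\bar G$.

Embed $G$ in $\mathbb G_m$ by $\chi$. The induced space $(Y\times Y)\times^G\mathbb G_m$ is a torsor over $S$ under $\mathbb G_m/\mu_p$, and the semi-invariant trivialises it. Therefore
$$\operatorname{Ch}_G(Y\times Y)=\operatorname{Ch}_{\mathbb G_m}(S\times\mathbb G_m/\mu_p)=\operatorname{Ch}_{\mu_p}(S)=\operatorname{Ch}(S)[u],$$
where $\mu_p$ acts trivially on $S$.

The class $[\Delta_Y]$ lies in the coefficient ring $\operatorname{Ch}(S)=\operatorname{Ch}_{\bar G}(Y\times Y)$. Comparing the coefficients of $u$ in (1) shows that it is zero. ∎

### 3.3 Two towers

For $k\ge0$ define $A_k\subset\mathbb A^{k+2}$ by
$$A_k:\quad x_1^2+x_2^3+1+y_1^p+y_1y_2^p+\dots+y_{k-1}y_k^p=0.$$
Let $\mu_{p^k}$ act trivially on $x_1,x_2$, and on $y_j$ with weight
$$w_j=(-1)^{j-1}p^{k-j}.$$
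We have $pw_1=p^k$ and $w_{j-1}+pw_j=0$, so the equation is invariant.

The second tower is for $p=3$. Let $v=(v_0,v_1,v_2)$, let $\Gamma(v)$ define a smooth plane cubic, and let $b(v)$ be a nonzero linear form. For $k\ge0$ define $B_k\subset\mathbb A^{k+3}$ by
$$B_k:\quad \Gamma(v)+1+b(v)y_1^3+y_1y_2^3+\dots+y_{k-1}y_k^3=0.$$
Let $\mu_{3^{k+1}}$ act on $v$ with weight $w'_0$ and on $y_j$ with weight $w'_j$, where
$$w'_0=3^k,\qquad w'_{j-1}+3w'_j=3^{k+1}.$$
Each $w'_j$ is an integer of $3$-adic valuation $k-j$.

In both towers, the terms involving $y$ are absent when $k=0$.

**Proposition 10.** *None of these actions on $A_k$ or $B_k$ is negligible.*

*Proof.* All the equations are irreducible. For $A_k$, the polynomial added to $x_1^2$ has odd degree in $x_2$. For $B_k$, the part of top degree in $v$ is the irreducible form $\Gamma$, whose coefficients are constant.

If $k\ge1$, the subgroup of order $p$ moves only $y_k$. Proposition 9 passes to the divisor $y_k=0$, with the faithful action of the quotient group. We repeat this $k$ times.

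The first tower ends at the elliptic curve $A_0$ with the trivial group, and Example 8 applies.

The second ends at $\{\Gamma(v)+1=0\}$, on which $\mu_3$ acts by scalars. In the coordinates $z_i=v_i/v_0$ and $y=1/v_0$, this surface is
$$\Gamma(1,z_1,z_2)+y^3=0,$$
and $\mu_3$ moves only $y$. One more application of Proposition 9 brings us to a smooth plane cubic, and Example 8 applies again. ∎

### 3.4 Twisting over an elliptic curve

Let $E$ be a smooth affine curve of genus one, and let $\lambda$ be a function on $E$ with a simple zero at a point $e$. Define
$$\Phi=x_1^2+x_2^3+1+\lambda y_1^p+y_1y_2^p+\dots+y_{k-1}y_k^p .$$

For $p=3$, let $\Gamma$ and $b$ now have coefficients in $\mathcal O_{E,e}$. Assume that at $e$ they specialise to a smooth cubic and a nonzero linear form. Define
$$\Psi=\Gamma(v)+\lambda+b(v)y_1^3+y_1y_2^3+\dots+y_{k-1}y_k^3 .$$

After shrinking $E$ around $e$, each equation defines a variety $Z$ fibred over $E$.

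**Proposition 11.** *The complex varieties $\{\Phi=0\}$ and $\{\Psi=0\}$ do not satisfy $(R_p)$, where $p=3$ in the second case.*

*Proof.* Put $N=p^k$ in the first case and $N=3^{k+1}$ in the second, and let $G=\mu_N$. Let $C\to E$ be the normalised cover $\sigma^N=\lambda$. The unique point $o\in C$ over $e$ is fixed by $G$.

In the first case, the coordinates $\sigma^{w_j}y_j$ turn $\Phi$ into the equation of $A_k$. In the second, use the coordinates $\sigma^{-w'_0}v$ and $\sigma^{-w'_j}y_j$, and divide $\Psi$ by $\sigma^N$. This replaces its term $\lambda$ by $1$.

In either case we obtain a $G$-equivariant family $\mathcal Y\to C$ near $o$, which agrees with $Z\times_EC$ away from $o$. Its fibre $\mathcal Y_o$ is $A_k$ or $B_k$. The action on this fibre is that of Section 3.3, up to an automorphism of $G$.

Suppose that $Z$ satisfies $(R_p)$. Apply Lemma 6(c) and (d), and spread out. We get a dense open set $V\subset Z$, smooth over an open set $E'\subset E$, with
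$$[\Delta_V]=0\quad\text{in }\operatorname{Ch}(V\times_{E'}V).$$
We may assume that the preimage $C'$ of $E'$ is a $G$-torsor over it, that $o\notin C'$, and that $C=C'\cup\{o\}$.

Remove from $\mathcal Y$ the closure of $\mathcal Y_{C'}\setminus(V\times_{E'}C')$, and the points where $\mathcal Y\to C$ is not smooth. The result $\mathcal V$ is smooth over $C$, and its fibre $\mathcal V_o$ is dense in $\mathcal Y_o$.

The equivariant class of the relative diagonal in $\mathcal V\times_C\mathcal V$ vanishes over $C'$. So it is the pushforward of a class $\beta$ on $\mathcal V_o\times\mathcal V_o$. Restricting to that fibre gives
$$[\Delta_{\mathcal V_o}]=c_1(T_oC)\,\beta .$$
After we shrink $\mathcal V_o$, a semi-invariant function trivialises the character $T_oC$, and the right side vanishes. So the action on $\mathcal Y_o$ is negligible, contrary to Proposition 10. ∎

## 4 Degenerations of complete intersections

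### 4.1 The secant quintic

Substituting two quadrics for $x_1,x_2$ in $\Phi$ costs degree $6$. To reach quintics at the prime $3$, we use the following classical fact instead.

**Lemma 12.** *Let $E\subset\mathbb P^4$ be an elliptic normal quintic. There is a form $F$ of degree at most $5$ with multiplicity $3$ along $E$, whose leading term at a general point of $E$ is a smooth cubic form on the normal space.*

*Proof.* Let $F$ be the reduced equation of the secant hypersurface of $E$. A general plane projection of $E$ has $6-1=5$ nodes. So a general line meets five secants, and $\deg F\le5$.

Let $\mu$ be the multiplicity of $F$ along $E$. If $\mu\ge4$, then every partial derivative of $F$ has at least six zeros on a general secant. It therefore vanishes on the secant hypersurface, which is impossible. So $\mu\le3$.

At a general $e\in E$, the leading term of $F$ is a nonzero form of degree $\mu$ on the normal space. It vanishes on the directions of the secants through $e$. These directions make up the image of $E$ under projection from its tangent line at $e$. That projection is given by the complete linear system $|\mathcal O_E(1)(-2e)|$ of degree $3$, so its image is a smooth plane cubic. Hence $\mu=3$, and the leading term defines this cubic. ∎

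### 4.2 The equations

Fix $n\ge3$ and a prime $p<d$. We construct, over $\overline{\mathbb Q}$, a smooth morphism $t\colon M\to\mathbb A^1$ and functions $h_1,\dots,h_c$ on $M$ with three properties.

1. There is a morphism $M\to\mathbb A^{n+c}\times\mathbb A^1$ which is an isomorphism over $t\ne0$.
2. For $t\ne0$, each $h_i$ is a polynomial of degree at most $d_i$ on $\mathbb A^{n+c}$.
3. On the fibre $t=0$, the $h_i$ cut out, over a neighbourhood of $e\in E$, one of the varieties $Z$ of Proposition 11.

In every case $E$ is an affine curve of genus one in a coordinate space $\mathbb A^r$, and $\lambda$ is an affine linear function on $\mathbb A^r$ with a simple zero at $e$. Each $h_i$ that is not specified below is a new coordinate of its own.

| Case | Range | Curve $E$ | Use of $t$ | Bound on $\deg h_c$ | $n$ |
|---|---|---|---|---|---|
| I | $d\ge6$ | $Q_1=Q_2=0$ in $\mathbb A^3$ | $tx_1=Q_1,\ tx_2=Q_2$ | $\max(6,p+1)$ | $k+2$ |
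| II | $d=5,\ p=2$ | $Q_1=Q_2=0$ in $\mathbb A^3$ | $tx_1=Q_1,\ ty_1=Q_2$ | $5$ | $k+2$ |
| III | $d=5,\ p=3$ | quintic in $\mathbb A^4$ | normal cone of $E$ | $5$ | $k+3$ |
| IV | $d\le4$ | cut out by other $h_i$ | none | $\max(3,p+1)$ | $k+2$ |

*Table 1: the four degenerations.*

**Case I.** Let $Q_1,Q_2$ be quadrics meeting transversally in $E$. The coordinates of $\mathbb A^{n+c}$ are those of $\mathbb A^3$, together with $y_1,\dots,y_k$ and $c-1$ more. Define $M$ by adjoining $x_1,x_2$ subject to $tx_i=Q_i$, and put $h_c=\Phi$. For $t\ne0$ this reads
$$h_c=t^{-2}Q_1^2+t^{-3}Q_2^3+1+\lambda y_1^p+y_1y_2^p+\dots+y_{k-1}y_k^p .$$
The fibre of $M$ at $t=0$ is the product of $E$ with an affine space, on which $x_1,x_2$ are free coordinates.

**Case II.** Proceed as in Case I, but let $x_2$ be a coordinate of $\mathbb A^{n+c}$ in place of $y_1$, and impose $ty_1=Q_2$. The terms of $\Phi$ involving the quadrics are
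$$t^{-2}Q_1^2,\qquad t^{-2}\lambda Q_2^2,\qquad t^{-1}Q_2y_2^2,$$
the last only if $k\ge2$. They have degrees $4$, $5$ and $4$.

**Case III.** Take $E$ and $F$ from Lemma 12, in an affine chart $\mathbb A^4$, and let $I$ be the ideal of $E$. Since $15>10$, there is a nonzero quadric $Q\in I$. Its singular locus is linear, so it does not contain $E$. Hence $Q$ induces a nonzero linear form $b$ on the normal space at a general point $e$.

Let $M$ be the product of the deformation to the normal cone, $\operatorname{Spec}\mathcal O(\mathbb A^4)[t,I/t]$, with $\mathbb A^{k+c-1}$. Put
$$h_c=t^{-3}F+\lambda+t^{-1}Qy_1^3+y_1y_2^3+\dots+y_{k-1}y_k^3 .$$
This function is regular on $M$ because $F\in I^3$. Trivialise the normal bundle of $E$ near $e$. By Lemma 12, the restriction of $h_c$ to $t=0$ has the form $\Psi$.

**Case IV.** The hypothesis on $\mathbf d$ says that either $c\ge3$, or $c=2$ and $d_1\ge3$. In the first case let $h_1,h_2$ be two quadrics cutting out $E\subset\mathbb A^3$. In the second let $h_1$ be a smooth cubic cutting out $E\subset\mathbb A^2$. Take $M=\mathbb A^{n+c}\times\mathbb A^1$, with all the $x_i$ and $y_j$ among its coordinates, and put $h_c=\Phi$.

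### 4.3 Proof of Theorem 2(1)

The hypothesis on $\mathbf d$ gives $\sum d_i\ge c+3$. So if $n\le2$, then $X$ has a nonzero canonical form and is not even unirational. Assume from now on that $n\ge3$, and suppose that $X$ is $p$-retract rational.

Choose polynomials $G_i$ of degree $d_i$ on $\mathbb A^{n+c}$ whose coefficients are algebraically independent complex numbers. Consider
$$\{h_1+tG_1=\dots=h_c+tG_c=0\}\subset M_{\mathbb C}.$$
The coefficients of these equations are algebraically independent over $\mathbb Q$. So the generic fibre is a dense open set of a smooth complete intersection $X'$ of multidegree $\mathbf d$ over $\mathbb C(t)$.

The data in Definition 1 for $X$ are defined over a finitely generated field containing the coefficients of $X$. Embed this field in $\overline{\mathbb C(t)}$ so that the coefficients of $X$ go to those of $X'$. It follows that $X'$ is $p$-retract rational over a finite extension $K'$ of $\mathbb C(t)$.

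By property 3 and the Jacobian criterion, our family is smooth over $\mathbb A^1$ at the generic point of $Z$. In particular $Z$ lies in the closure of the generic fibre. Pull the family back to a valuation ring of $K'$ over $t=0$, take the closure of its generic fibre, and choose a projective compactification.

Lemma 6(a) and (b) now show that $Z$ satisfies $(R_p)$. This contradicts Proposition 11. ∎

Corollary 3 follows. A dominant map $\mathbb P^{n+r}\dashrightarrow X\times\mathbb P^r$ of degree prime to $p$ has a closed point of degree prime to $p$ over a general $\mathbb C(X)$-point of $\mathbb P^r$. It would therefore make $X$ $p$-retract rational.

## A Parametrisations at the primes $p\ge d$

We use the construction by penultimate tangent lines, due to Morin and recently revisited by R. Cheng. Our only task is to see which primes it introduces.

### A.1 The generic member containing a linear space

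In this Appendix we allow $d_i=1$. Fix a coordinate subspace $\Lambda=\mathbb P^r\subset\mathbb P^N$. The *generic member of type $(\mathbf d,r,N)$* is cut out by forms $F_1,\dots,F_c$ that vanish on $\Lambda$ and whose remaining coefficients are indeterminates. It is defined over the field $K$ that these indeterminates generate over $\mathbb Q$. By Bertini it is smooth away from $\Lambda$, so it is normal and geometrically integral for $N$ large.

**Proposition 13.** *For $r$ large in terms of $\mathbf d$, and $N$ large in terms of $\mathbf d$ and $r$, the generic member $X$ is $p$-retract rational over $K$ for every prime $p\ge\max d_i$.*

*Proof.* We use lexicographic induction on the numbers of equations of each degree, starting from the top degree. If all the equations are linear, there is nothing to prove. So let $d=d_c\ge2$ be the largest degree.

Consider pairs $(y,l)$, where $y\in\Lambda$ and $l$ is a line through $y$. We require that $l$ lies in $\{F_i=0\}$ for $i<c$, and meets $\{F_c=0\}$ to order at least $d-1$ at $y$. Expand
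$$F_i(y+sv)=\sum_{j=1}^{d_i}s^jF_{ij}(y;v).$$
The conditions are $F_{ij}=0$ for $i<c$ and all $j$, and $F_{cj}=0$ for $j\le d-2$.

Let $y$ be the generic point of $\Lambda$, normalised by $y_0=1$, and take $v_0=0$. The $F_{ij}$ are then independent generic forms in $v$ vanishing on $\Lambda\cap\{v_0=0\}$. So the lines through $y$ form a field extension of a generic member of type $(\mathbf d',r-1,N-1)$, where $\mathbf d'$ has one equation of degree $d$ fewer.

Let $T$ be the component of the variety of pairs that dominates $\Lambda$. By induction, and because $\Lambda$ is rational, $T$ is $p$-retract rational over $K$.

Send $(y,l)$ to the residual point $x$ of $l\cap\{F_c=0\}$. For $x\in X\setminus\Lambda$, the corresponding conditions on $y\in\Lambda$ are
$$F_{ij}(y;x)=0\quad(i<c,\ 1\le j<d_i),\qquad F_{cj}(y;x)=0\quad(1\le j\le d-2). \tag{2}$$
The triples $(F,x,y)$ satisfying $F(x)=0$ and (2) form a vector bundle over $(\mathbb P^N\setminus\Lambda)\times\Lambda$. This bundle is birational to the total space of the varieties $T$ as $F$ varies.

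Taking $x$ to be a coordinate point shows that the equations (2) are independent generic forms in $y$. Their degrees lie between $1$ and $d-1$. So for $r$ large the map $T\dashrightarrow X$ is dominant, and its generic fibre is birational to a smooth complete intersection of degree prime to $p$. By taking a general linear section, we find a closed point of degree prime to $p$ in any dense open set of this fibre.

Let $U\to T$ be as in Definition 1. Over some dense open set $T^\circ$ it has a finite étale multisection of degree prime to $p$. Choose our closed point in $T^\circ$, and then a point of the multisection above it whose relative degree is prime to $p$. This is a closed point of degree prime to $p$ in the generic fibre of $U\dashrightarrow X$. ∎

### A.2 Proof of Theorem 2(2)

Fix $r$ as in Proposition 13. For $N$ large, every complete intersection of multidegree $\mathbf d$ in $\mathbb P^N$ over an algebraically closed field contains an $r$-plane. So the generic member, moved by a generic element of $\mathrm{GL}_{N+1}$, has algebraically independent coefficients.

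By Proposition 13 it is $p$-retract rational over its finitely generated field of definition. Embed that field in $\mathbb C$, sending the coefficients to those of the given very general $X$. ∎
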